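\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\one}{\mathbf 1}
\newcommand{\e}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Exponential interactions up to the critical charge]{Stochastic quantization of exponential interactions up to the critical charge}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
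We settle two open cases of the stochastic quantization problem for exponential interactions on the two-dimensional torus. One is that of charges of both signs beyond the $L^2$ regime, and includes the sinh-Gordon model. The other is that of the critical charge, even for a single exponential. We prove that for any bounded mixture of charges the solutions of the mollified equations converge in probability, on every time interval, to the pathwise unique solution of an equation driven by Gaussian multiplicative chaos. Subcritical and critical charges persist in the limit, while Wick-ordered supercritical charges disappear. We also show that the limit dynamics preserves the Gibbs measure.
\end{abstract}

\maketitle

\section{Introduction}

Let $\T=\R^2/\mathbb Z^2$, $T>0$, $L=\partial_t-\Delta+1$, let $\xi$ be a space-time white noise on $\R\times\T$, and let
\begin{enumerate}
\item[(H)] $\sigma$ be a finite positive Borel measure on $A=[-\bar a,\bar a]$, where $2\le\bar a<\infty$.
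\end{enumerate}
We study the equation
\begin{equation}\label{formal}
L\Phi+\int_A a:\!e^{a\Phi}\!:\,\sigma(da)=\sqrt{4\pi}\,\xi\quad\text{in }Q:=[0,T]\times\T.
\end{equation}
The points of $A$ are called \emph{charges}. The choice $\sigma=\delta_a$ gives the $\exp(\Phi)_2$, or massive Liouville, model, and $\sigma=\delta_a+\delta_{-a}$ gives the sinh-Gordon model. In the literature one often uses $\alpha=\sqrt{2\pi}\,a$, so that $|a|=2$ corresponds to $\alpha^2=8\pi$.

The stationary solution $X$ of $LX=\sqrt{4\pi}\,\xi$ has covariance $-\log|x-y|+O(1)$ at each time, so the exponentials must be renormalized. Fix an even, non-negative $\rho\in C_c^\infty(B(0,1))$ with integral one. Put $\rho_\e=\e^{-2}\rho(\cdot/\e)$, $X_\e=\rho_\e*X$ (convolution in space), $c_\e=\E X_\e(t,x)^2$, and
\[
\kappa_\e(a)=\sqrt{\log(1/\e)}\quad\text{if }|a|=2,\qquad \kappa_\e(a)=1\quad\text{otherwise}.
\]
Given $y_0\in L^1(\T)$, let $\Phi_\e$ solve
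\begin{equation}\label{moll}
L\Phi_\e+\int_A a\,\kappa_\e(a)e^{a\Phi_\e-a^2c_\e/2}\,\sigma(da)=\sqrt{4\pi}\,\rho_\e*\xi,\qquad \Phi_\e(0)=\rho_\e*(X(0)+y_0).
\end{equation}
The problem is to decide whether $\Phi_\e$ converges and to find a well-posed equation for the limit. At a fixed time the measures $\kappa_\e(a)e^{aX_\e-a^2c_\e/2}dx$ converge to a Gaussian multiplicative chaos, which is non-trivial exactly when $|a|\le2$. This is therefore the natural range of charges.

For a single charge, Garban \cite{G} constructed solutions when $|a|<2\sqrt2-2$. Oh, Robert and Wang \cite{ORW} and Hoshino, Kawabi and Kusuoka \cite{HKK1} reached the $L^2$ regime $|a|<\sqrt2$, and \cite{HKK2} covers $|a|<2$. The last three results rely on the fixed sign of the nonlinearity, which bounds $a(\Phi-X)$ from above. This bound is lost when charges of both signs are present. In that case the fixed point argument of \cite{ORW} gives local solutions for $|a|<2\sqrt2-2$, and Kusuoka and Nagoji \cite{KN} obtained global solutions for mixtures of charges in the $L^2$ regime. See also \cite{AKMR} for Dirichlet form methods and \cite{BD} for the elliptic sinh-Gordon equation. To our knowledge, two cases have remained open: charges of both signs with $\sqrt2\le|a|<2$, and the critical charge $|a|=2$, even for one exponential. The second case has a difficulty of its own: the expected mass of the approximate chaos diverges like $\sqrt{\log(1/\e)}$.

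Our main result (Theorem \ref{main}) covers both cases and needs nothing beyond (H). It states that
\[
\Phi_\e-X_\e\to Y\quad\text{in }C([0,T];L^1(\T)),\text{ in probability},
\]
where $Y$ is the unique solution of the shifted equation (in the manner of Da Prato and Debussche \cite{DD})
\begin{equation}\label{limit}
LY+\int_A a\,e^{aY}M(da,\cdot)=0,\qquad Y(0)=y_0.
\end{equation}
Here $M=dt\,M_t(da,dx)$, and $M_t$ is the $\sigma$-mixture of the chaos measures of $X(t)$ with charges $|a|\le2$. The nonlinear term is a finite measure, so \eqref{limit} holds in the sense of distributions. Charges with $|a|>2$ leave no trace in the limit; other normalizations of these charges are not considered here. The solution does not depend on $\rho$ and is an $L^1$ contraction in $y_0$. Moreover, $\Phi=X+Y$ preserves the Gibbs measure of the model (Theorem \ref{gibbs}).

The proof rests on the idea by which Klimsiak \cite{K} treated a problem of Brezis, Marcus and Ponce \cite{BMP} on the equation $-\Delta u+g(u)=\rho_n*\mu$. One replaces the datum by an \emph{admissible} one that is close in total variation. For the new datum the nonlinearity is controlled by a linear potential, and the $L^1$ estimate of Brezis--Strauss type \cite{BS} bounds the error uniformly in the mollification. This needs monotonicity but no sign condition. We apply it to \eqref{limit}, where the chaos is both the datum and the coefficient of the absorption (Proposition \ref{apriori}). To deal with the divergent mass we first subtract a random function $Z_\e$, built on the space-time boxes where the field is exceptionally large. The function $LZ_\e$ is uniformly integrable, while the factor $e^{aZ_\e}$ removes the excess mass (Proposition \ref{corrector}).

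Several other tools are borrowed. Our equi-admissible families are a variant of the equidiffuse sequences of \cite{MP}, and measure-valued absorption under Morrey conditions was studied in \cite{SV}. Truncation of moments by barriers is standard for chaos and branching random walks \cite{AS,B,DRSV}, and we decompose the noise as in the cone construction of \cite{BM}. That critical chaos can drive a diffusion was shown in \cite{RV}.

\section{Notation and basic notions}

We write $\|\cdot\|_p$ for the norm of $L^p(\T)$ and $\|\mu\|$ for the total variation of a measure. Functions are identified with the measures of which they are densities. Weak convergence is tested on continuous functions. If $\mu$ is a measure on $A\times Q$ or $A\times\T$, then $\langle\mu\rangle$ is its marginal on $Q$ or $\T$. Constants $c,C>0$ depend only on $T,\rho,\sigma,\bar a$, unless an index shows otherwise.

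\subsection{Admissible measures}

Put $\omega(r)=\log^{-2}(e/r)$ for $0<r\le1$. Let $\cA_\Lambda$ be the set of signed measures $\mu$ on $A\times Q$ such that
\[
|\mu|(A\times J\times B(x,r))\le\Lambda|J|\,\omega(r)
\]
for all intervals $J\subset[0,T]$ and all open discs of radius $r\le1$. Note that $B(x,1)=\T$. We use the same notation for measures on $Q$. Elements of $\bigcup_\Lambda\cA_\Lambda$ are called \emph{admissible}. The set $\cA_\Lambda$ is weakly compact, and it contains $\mu'$ whenever it contains $\mu$ and $|\mu'|\le|\mu|$. Hence
\[
d_\Lambda(\mu):=\min\{\|\mu-\mu'\|:\mu'\in\cA_\Lambda\}
\]
is attained at some $\mu'=h\mu$ with $0\le h\le1$, is weakly lower semicontinuous, and is non-decreasing in $|\mu|$. Also $d_{\Lambda+\Lambda'}(\mu+\mu')\le d_\Lambda(\mu)+d_{\Lambda'}(\mu')$ and $d_{\lambda\Lambda}(\lambda\mu)=\lambda d_\Lambda(\mu)$ for $\lambda>0$.

\begin{definition}
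A sequence $(\mu_n)$ of finite measures is \emph{equi-admissible} if $\sup_nd_\Lambda(\mu_n)\to0$ as $\Lambda\to\infty$. The closure of the admissible measures in total variation is denoted by $\cM_0$. A positive $\sigma$-finite measure is \emph{diffuse} if it is absolutely continuous with respect to an element of $\cM_0$.
\end{definition}

An equi-admissible sequence is bounded, its time marginals are uniformly integrable, and its weak limit points belong to $\cM_0$. Equi-admissibility is preserved by sums, by domination up to a constant, and by convolution in space with probability measures. A finite measure that is absolutely continuous with respect to a diffuse one belongs to $\cM_0$, as one sees by truncating its density.

For measures on $\T$ or $A\times\T$ we define $d^0_\Lambda$ in the same way, with $J$ and $|J|$ deleted. If $m_t=\sigma(da)\,m^a(t,x)\,dx$ has a bounded Borel density, approximation by simple functions gives
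\begin{equation}\label{slice}
d_\Lambda(dt\,m_t)\le\int_0^Td^0_\Lambda(m_t)\,dt,\qquad d^0_{\Lambda\|\sigma\|}(m_t)\le\int_Ad^0_\Lambda(m^a(t))\,\sigma(da).
\end{equation}
The first inequality also holds for bounded functions on $Q$. For a positive measure $m$ on $\T$ with bounded density,
\begin{equation}\label{energy}
d^0_{C\Lambda}(m)\le\frac{\mathcal E(m)}{\Lambda},\qquad\text{where }\ \mathcal E(m):=\iint\frac{m(dx)\,m(dy)}{\omega(|x-y|)}.
\end{equation}
Indeed, the set where $\int\omega(|x-y|)^{-1}m(dy)>\Lambda$ has $m$-measure at most $\mathcal E(m)/\Lambda$. A disc of radius $r$ not contained in this set has mass at most $\Lambda\omega(\min(2r,1))\le C\Lambda\omega(r)$.

\subsection{Definition of a solution, $L^1$ estimates}

Let $p_t$ be the kernel of $e^{t(\Delta-1)}$ on $\T$. For $u_0\in L^1(\T)$, a finite measure $\mu$ on $Q$ and $t>0$, put
\[
G(u_0,\mu)(t,x)=\int_\T p_t(x-y)u_0(y)\,dy+\int_{\{s<t\}}p_{t-s}(x-y)\,\mu(ds,dy)
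\]
where the integrals converge absolutely, and zero elsewhere. At $t=0$ we set $G(u_0,\mu)=u_0$.

\begin{lemma}\label{linear}
Let $u=G(u_0,\mu)$.
\begin{enumerate}[\rm(i)]
\item If $u_0\in C(\T)$ and $\mu\in\cA_\Lambda$, then $u$ is continuous and $|u|\le\|u_0\|_\infty+C\Lambda$. If moreover $\cA_\Lambda\ni\mu_n\to\mu$ weakly, then $G(u_0,\mu_n)\to u$ uniformly.
\item In general, for every $m\in\cA_\Lambda$ the integrals defining $u$ converge absolutely $|m|$-a.e., and
\begin{equation}\label{lin}
\sup_t\|u(t)\|_1\le\|u_0\|_1+\|\mu\|,\qquad\int|u|\,d|m|\le C\Lambda(\|u_0\|_1+\|\mu\|).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
If $\mu\in\cA_\Lambda$, then $|\mu|=dt\,\mu_t$ with $\mu_t(B(x,r))\le\Lambda\omega(r)$ for a.e.\ $t$. Covering $\T$ by discs of radius $\sqrt s$ and using the Gaussian bound, we get
\[
\int p_s(x-y)\,\mu_t(dy)\le C\Lambda s^{-1}\omega(\sqrt s),\qquad 0<s\le1.
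\]
The right-hand side is integrable at $s=0$. Thus time lags smaller than $\eta$ contribute at most $C\Lambda/\log(1/\eta)$. Once they are cut off smoothly, the kernel is continuous. This proves (i). The same bound applies to the backward potential of $|m|$, and (ii) follows from Fubini's theorem.
\end{proof}

In particular, if $\mu\in\cM_0$, then $u\in C([0,T];L^1(\T))$. Also, $G$ is linear almost everywhere with respect to any diffuse measure.

\begin{lemma}\label{cont}
Let $\mu_n\to\mu$ weakly on $Q$ and $m_n\to m$ weakly on $A\times Q$, both sequences being equi-admissible, and let $u_{0,n}\to u_0$ in $L^1(\T)$. Put $u_n=G(u_{0,n},\mu_n)$ and $u=G(u_0,\mu)$. Then $u_n\to u$ in $C([0,T];L^1(\T))$, and
\[
\int F(a,z,u_n(z))\,m_n(da,dz)\to\int F(a,z,u(z))\,m(da,dz)
\]
for every bounded continuous $F$ that is uniformly Lipschitz in its last variable.
\end{lemma}

\begin{proof}
Let $\eta>0$. First choose $\Lambda\ge1$ and $m_n'\in\cA_\Lambda$ with $\|m_n-m_n'\|\le\eta$. Then choose $\Lambda'$, $\mu_n'\in\cA_{\Lambda'}$ and $u_0'\in C(\T)$ such that
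\[
\|\mu_n-\mu_n'\|+\|u_{0,n}-u_0'\|_1\le\eta/\Lambda\quad\text{for large }n.
\]
Every subsequence has a further one along which $m_n'\to m'$ and $\mu_n'\to\mu'$ weakly, and the limits satisfy the same bounds. By Lemma \ref{linear}(i), $G(u_0',\mu_n')\to G(u_0',\mu')$ uniformly, so both assertions hold for the primed objects. By \eqref{lin}, removing the primes changes each quantity by at most $C_F\eta$.
\end{proof}

\begin{definition}\label{sol}
Let $M$ be a diffuse measure on $A\times Q$, let $\mu\in\cM_0$ be a measure on $Q$, and let $y_0\in L^1(\T)$. A Borel function $Y:Q\to\R$ is a \emph{solution} of
\begin{equation}\label{det}
LY+\langle ae^{aY}M\rangle=\mu,\qquad Y(0)=y_0,
\end{equation}
if its \emph{drift} $\nu:=ae^{aY}M$ is a finite measure on $A\times Q$ and $Y=G(y_0,\mu-\langle\nu\rangle)$.
\end{definition}

Equation \eqref{limit} is the case $\mu=0$.

\begin{proposition}\label{contraction}
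Let $Y_1,Y_2$ solve \eqref{det} with the same $M$, with data $(y_1,\mu_1)$, $(y_2,\mu_2)$ and drifts $\nu_1,\nu_2$. Then
\[
\max\Big\{\sup_t\|Y_1(t)-Y_2(t)\|_1,\ \|\nu_1-\nu_2\|\Big\}\le\|y_1-y_2\|_1+\|\mu_1-\mu_2\|.
\]
In particular \eqref{det} has at most one solution.
\end{proposition}

\begin{proof}
Let $\lambda\in\cM_0$, $u=G(u_0,\lambda)$ and $j(s)=\sqrt{s^2+\eta^2}-\eta$. We claim that
\[
\int_\T j(u(t))\le\int_\T j(u_0)+\int_{[0,t]\times\T}j'(u)\,d\lambda.
\]
For continuous $u_0$ and bounded $\lambda$ this is the chain rule, since $j''\ge0$ and $sj'(s)\ge0$. In general, take admissible measures $h_n\lambda\to\lambda$ in norm, with $0\le h_n\le1$, and put $\lambda_n=\rho_{1/n}*(h_n\lambda)$. The $\lambda_n$ are bounded functions, form an equi-admissible sequence, and converge weakly to $\lambda$. The claim follows from Lemma \ref{cont} with $u_{0,n}=\rho_{1/n}*u_0$ and $m_n=\one_{[0,t]}\lambda_n$. Letting $\eta\to0$ gives
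\[
\|u(t)\|_1\le\|u_0\|_1+\int_{[0,t]\times\T}\operatorname{sgn}(u)\,d\lambda.
\]
Apply this with $u_0=y_1-y_2$ and $\lambda=\mu_1-\mu_2-\langle\nu_1-\nu_2\rangle$. Since $y\mapsto ae^{ay}$ is non-decreasing for every $a$, we have $\operatorname{sgn}(Y_1-Y_2)(\nu_1-\nu_2)=|\nu_1-\nu_2|$, and the estimate follows.
\end{proof}

Suppose that $M$ has a bounded density with respect to $\sigma(da)\,dz$, that $\mu$ is a bounded function, and that $y_0$ is continuous. Write \eqref{det} as $LY+\langle a(e^{aY}-1)M\rangle=\mu-\langle aM\rangle$. The function $a(e^{ay}-1)$ has the sign of $y$. So the classical method of sub- and supersolutions gives a continuous solution with
\begin{equation}\label{barrier}
|Y|\le G\big(|y_0|,\,|\mu-\langle aM\rangle|\big).
\end{equation}

\subsection{Gaussian multiplicative chaos}

The law of $X(t)$ is the centered Gaussian measure $\gamma_0$ with covariance $2\pi(1-\Delta)^{-1}$. For a distribution $\phi$ on $\T$ put
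\[
M^a_\e[\phi]=\kappa_\e(a)e^{a\rho_\e*\phi-a^2c_\e/2},\qquad M_\e[\phi]=\sigma(da)\,M^a_\e[\phi](x)\,dx.
\]
We also write $M^a_\e(t,x)=M^a_\e[X(t)](x)$, $M_{\e,t}=M_\e[X(t)]$ and $M_\e=dt\,M_{\e,t}$. The following result is known.

\begin{proposition}\label{gmc}
Let $\phi$ have law $\gamma_0$ and let $|a|\le2$. As $\e\to0$, the measures $M^a_\e[\phi]$ converge weakly, in probability, to a non-trivial finite measure that does not depend on $\rho$. If $|a|<2$, their integrals against continuous functions also converge in $L^1(\gamma_0)$.
\end{proposition}

For $|a|<2$ see \cite{B,S} and \cite[Chapter 3]{BP}. For $|a|=2$ see \cite[Section 5]{JSW}, which builds on \cite{DRSV}, and the survey \cite{P}. These results concern covariances $-\log|x-y|+g(x,y)$ on planar domains, with $g$ continuous when $|a|<2$, and $g\in H^s_{\rm loc}$ for some $s>2$ when $|a|=2$. They apply in local charts of $\T$. There $g=g_1|x-y|^2\log|x-y|+g_2$ with smooth $g_1,g_2$, so $g\in H^s_{\rm loc}$ for all $s<3$.

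\section{Preparatory results}

\subsection{Deterministic estimates}

In this subsection $M_n=dt\,M_{n,t}$ are positive measures on $A\times Q$, each with a bounded density with respect to $\sigma(da)\,dz$. The functions $y_n\in C(\T)$ converge to $y_0$ in $L^1(\T)$. We assume that
\begin{enumerate}
\item[(C)] there are $Z_n\in C^\infty(Q)$ such that $(LZ_n)$ and $(e^{aZ_n}M_n)$ are equi-admissible, and
\[
\sup_n\Big(\|Z_n(0)\|_\infty+\int_0^T\|Z_n(t)\|_\infty\,dt\Big)<\infty.
\]
\end{enumerate}
The masses of $M_n$ need not be bounded.

\begin{proposition}\label{apriori}
Let $Y_n$ solve \eqref{det} with $M_n$, $y_n$ and $\mu=0$. Then the drifts $\nu_n=ae^{aY_n}M_n$ are equi-admissible.
\end{proposition}

\begin{proof}
Put $m_n=e^{aZ_n}M_n$. The function $U_n=Y_n-Z_n$ solves
\[
LU_n+\langle ae^{aU_n}m_n\rangle=-LZ_n,\qquad U_n(0)=y_n-Z_n(0),
\]
and its drift is $\nu_n$. The bounded functions $\mu_n=-LZ_n-\langle am_n\rangle$ form an equi-admissible sequence. Given $\eta>0$, choose $\Lambda$ and $0\le h_n\le1$ with $h_n\mu_n\in\cA_\Lambda$ and $\|\mu_n-h_n\mu_n\|\le\eta$. Choose $k$ so that the truncations $y_n'$ of $y_n$ at the levels $\pm k$ satisfy $\|y_n-y_n'\|_1\le\eta$ for all $n$. Let $U_n'$ solve
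\[
LU_n'+\langle ae^{aU_n'}m_n\rangle=\langle am_n\rangle+h_n\mu_n,\qquad U_n'(0)=y_n'-Z_n(0).
\]
By \eqref{barrier} and Lemma \ref{linear}(i), the $U_n'$ are bounded uniformly in $n$. Hence $|ae^{aU_n'}|\le\lambda$ for some $\lambda$ independent of $n$. By Proposition \ref{contraction}, $\|\nu_n-ae^{aU_n'}m_n\|\le2\eta$. Therefore
\[
d_{\lambda\Lambda'}(\nu_n)\le2\eta+\lambda\,d_{\Lambda'}(m_n).
\]
For large $\Lambda'$ this is at most $3\eta$, for all $n$.
\end{proof}

In the next statement $\pi_n$ are probability measures on $\T$ converging weakly to $\delta_0$. The case $\pi_n\ne\delta_0$ is needed only for Theorem \ref{gibbs}.

\begin{proposition}\label{closure}
Let $M=dt\,M_t$, where the $M_t$ are finite and $M_{n,t}\to M_t$ weakly for a.e.\ $t$. Let $Y_n$ be continuous functions such that the measures $\nu_n=ae^{aY_n}M_n$ are equi-admissible and $Y_n=G(y_n,-\pi_n*\langle\nu_n\rangle)$. Then $M$ is diffuse, \eqref{limit} has a unique solution $Y$, and $Y_n\to Y$ in $C([0,T];L^1(\T))$.
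\end{proposition}

\begin{proof}
By uniqueness we may pass to subsequences. So let $\nu_n\to\nu\in\cM_0$ weakly, and put $Y=G(y_0,-\langle\nu\rangle)$. Lemma \ref{cont} gives $Y_n\to Y$. It remains to show that $M$ is diffuse and that $\nu=ae^{aY}M$.

For $i\ge1$ let $J_n^i=\{t:\|Z_n(t)\|_\infty\le i\}$. By (C), the complement of $J_n^i$ has measure $O(1/i)$, uniformly in $n$. For fixed $i$ the measures $\one_{J_n^i}M_n\le e^{\bar ai}e^{aZ_n}M_n$ are equi-admissible. We may assume that for every $i$
\[
\one_{J_n^i}\to h_i\ \text{ weakly$^*$ in }L^\infty(0,T),\qquad\one_{J_n^i}\nu_n\to\nu^i\ \text{ weakly}.
\]
Then $0\le h_i\le1$ and $h_i\to1$ in $L^1(0,T)$. Also $\|\nu-\nu^i\|\to0$, because the time marginals of $|\nu_n|$ are uniformly integrable.

Let $\varphi\ge0$ be continuous on $A\times Q$, and put $f_n(t)=\int\varphi\,dM_{n,t}$ and $f(t)=\int\varphi\,dM_t$. Then $f_n\to f$ a.e., and $(\one_{J_n^i}f_n)_n$ is uniformly integrable. By Egorov's theorem $\int\one_{J_n^i}f_n\,dt\to\int h_if\,dt$. Thus $\one_{J_n^i}M_n\to h_iM$ weakly, and $h_iM\in\cM_0$. Since $\sup_ih_i>0$ a.e., the measure $M$ is diffuse.

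For $\theta\in C_c^1(\R)$ we have
\[
\theta(Y_n)\,\one_{J_n^i}\nu_n=\theta(Y_n)\,ae^{aY_n}\,\one_{J_n^i}M_n.
\]
Lemma \ref{cont} applies to both sides and yields $\theta(Y)\nu^i=\theta(Y)ae^{aY}h_iM$. As $\theta$ is arbitrary, $\nu^i=ae^{aY}h_iM$. Let $i\to\infty$ along a subsequence on which $h_i\to1$ a.e. By dominated convergence on sets of finite $|a|e^{aY}M$-measure, $\nu=ae^{aY}M$.
\end{proof}

\subsection{Probabilistic estimates}

We now verify a random version of (C). From here on $\e\le1/8$ is so small that $c_\e\ge2$, and constants do not depend on $\e$. We equip $\R\times\T$ with the parabolic distance given by $|(t,x)|=\max(|t|^{1/2},|x|)$. Balls in $\R\times\T$ refer to this distance. We have
\[
X_\e(z)=\int\cK(z-w)\,\xi(dw),\qquad\cK(t,x)=\sqrt{4\pi}\,\one_{\{t>0\}}(\rho_\e*p_t)(x)\ge0.
\]
The Gaussian bounds for $p_t$ give, for $w=(t,x)$ with $t>0$ and $2i+j\le2$,
\begin{equation}\label{kernel}
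|\partial_t^i\nabla^j\cK(w)|\le Ce^{-t}\min(|w|+\e,1)^{-2-2i-j}.
\end{equation}

The function $\psi(r)=\int_{|w|\ge r}\cK^2$ is continuous and strictly decreasing, with $\psi(0)=c_\e$. For $r\le1$,
\[
\psi(r)=4\pi\int_{r^2}^\infty(\rho_\e*\rho_\e*p_{2t})(0)\,dt+O(1)=\log\frac1{r+\e}+O(1).
\]
Here the region $\{t<r^2,\ |x|\ge r\}$ contributes $O(1)$ by \eqref{kernel}.

Put $N=\lfloor c_\e\rfloor$ and $v=c_\e/N\in[1,2]$, so that $k\le kv\le k+1$ for $k\le N$. Define $\infty=r_0>r_1>\dots>r_N=0$ by $\psi(r_k)=kv$. For $k<N$ we have $1\le\psi(0)-\psi(r_k)\le C(r_k/\e)^4$, whence $r_k\ge c\e$. Together with the above asymptotics and the decay in \eqref{kernel}, this gives
\begin{equation}\label{radii}
ce^{-k}\le r_k\le Ce^{-k}\quad(1\le k<N),\qquad ce^{-N}\le\e\le Ce^{-N}.
\end{equation}
Set
\[
X^k(z)=\int_{|z-w|\ge r_k}\cK(z-w)\,\xi(dw),\qquad b_k=k^{1/12}.
\]
For fixed $z$, the sequence $0=X^0(z),\dots,X^N(z)=X_\e(z)$ is a centered Gaussian random walk with step variance $v$. Its steps after time $k$ depend only on the noise in $B(z,r_k)$.

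\begin{lemma}\label{sup}
If $1\le k\le N$ and $B$ is a ball of radius at most $e^{-k}$, then
\[
\PP\Big(\sup_B\pm X^k>2k+b_k\Big)\le Ce^{-2k-2b_k}.
\]
\end{lemma}

\begin{proof}
Let $h=|z-z'|\le e^{-k}$. The kernel $\cK\one_{\{|w|\ge r_k\}}$ is bounded by $Ce^{2k}$. It is discontinuous only on the sphere $\{|w|=r_k\}$ and on the disc $\{t=0,\ |x|\le\e\}$. The points $w$ for which the segment from $w$ to $w+z'-z$ meets one of these sets have measure at most $Che^{-3k}$. At the other points, \eqref{kernel} bounds the increment of the kernel by $Che^{-t}\min(|w|+e^{-k},1)^{-3}$, and the increment vanishes for $t<-1$. Squaring and integrating,
\[
\E\big(X^k(z)-X^k(z')\big)^2\le Ce^kh.
\]
By Dudley's theorem, $X^k$ has a continuous version and $\E\sup_BX^k\le C$. Gaussian concentration gives $\E\exp(2\sup_BX^k)\le Ce^{2kv}\le Ce^{2k}$ (see \cite[Chapters 1, 2]{AT} for both results). Markov's inequality and symmetry complete the proof.
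\end{proof}

Let $(S_k)$ be a centered Gaussian random walk with step variance $v$ and $S_0=0$. For $\beta\ge0$,
\begin{equation}\label{ballot}
\PP\Big(\max_{l\le m}S_l\le\beta\Big)\le\frac{C(1+\beta)}{(m+1)^{1/2}},\qquad
\PP\Big(\max_{l\le m}S_l\le\beta,\ S_m\ge-\beta\Big)\le\frac{C(1+\beta)^3}{(m+1)^{3/2}}.
\end{equation}
The first bound is classical \cite{Ko,AS}. To get the second, apply the first to the initial third of the walk and, with $2\beta$, to the reversed final third. Given these two pieces, the increment over the middle third must lie in an interval of length $2\beta$, and its density is at most $Cm^{-1/2}$.

\begin{lemma}\label{walk}
Let $0\le i,K\le N$. Let $E_{i,K}$ be the event that $S_k\le b_k$ for all $i<k\le N$ and, if $K>i$, that in addition $S_k\ge-b_k-2$ for some $k\in[K,N]$. Then
\[
\PP(E_{i,K}\mid S_0,\dots,S_i)\le C(1+|S_i|)^3(i+1)^{3/2}(K+1)^{-1/4}N^{-1/2}.
\]
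\end{lemma}

\begin{proof}
On $E_{i,K}$ take $k$ as in the definition if $K>i$, and $k=i$ otherwise. Let $m$ be a point at which $S$ is maximal on $[k,N]$, and put $\beta=b_m+|S_i|+2$. Then $m\ge\max(K,i)$, and
\[
\max_{i\le l\le m}(S_l-S_i)\le\beta,\qquad S_m-S_i\ge-\beta,\qquad\max_{m\le l\le N}(S_l-S_m)\le0.
\]
We sum over $m$, using \eqref{ballot} and $(m-i+1)(i+1)\ge m+1$. The conditional probability is at most
\[
C(1+|S_i|)^3(i+1)^{3/2}\sum_{m=K}^N(m+1)^{-5/4}(N-m+1)^{-1/2}.
\]
Splitting the sum at $N/2$ shows that it is at most $C(K+1)^{-1/4}N^{-1/2}$.
\end{proof}

\begin{proposition}\label{corrector}
There are random functions $Z_\e\in C^\infty(Q)$ such that, with suprema taken over all $\e$ and $t\in[0,T]$,
\begin{enumerate}[\rm(i)]
\item $\sup\E\|Z_\e(t)\|_\infty<\infty$;
\item $\sup\E\,d^0_\Lambda(LZ_\e(t))\to0$ as $\Lambda\to\infty$;
\item $\sup\E\,d^0_\Lambda(e^{aZ_\e(t)}M_{\e,t})\to0$ as $\Lambda\to\infty$.
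\end{enumerate}
Moreover, for every $t\in[0,T]$,
\begin{enumerate}
\item[\rm(iv)] $\E\|\one_{\{|a|>2\}}e^{aZ_\e(t)}M_{\e,t}\|\to0$ as $\e\to0$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1. Construction, and proof of \textup{(i)} and \textup{(ii)}.}
By \eqref{radii} there are constants $\vartheta\in(0,1/8)$ and $j_0\in\mathbb N$ such that $\ell_k:=\vartheta e^{-k}$ satisfies
\begin{equation}\label{gap}
r_k-3\ell_k\ge r_{\min(k+j_0,N)},\qquad1\le k<N.
\end{equation}
For $1\le k\le N$ let $\Sigma_k$ be a maximal $\ell_k$-separated subset of $Q$. The balls $B(\zeta,2\ell_k)$, $\zeta\in\Sigma_k$, have bounded overlap, and at most $Ce^{2k}$ of them meet a given time slice. Choose smooth functions $0\le\chi_{k,\zeta}\le1$, equal to one on $B(\zeta,\ell_k)$ and supported in $B(\zeta,2\ell_k)$, such that
\[
|\partial_t\chi_{k,\zeta}|+|\Delta\chi_{k,\zeta}|\le Ce^{2k},\qquad|\nabla\chi_{k,\zeta}|^2\le Ce^{2k}\chi_{k,\zeta}.
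\]
Let $F^\pm_{k,\zeta}$ be the event that $\sup_{B(\zeta,\ell_k)}\pm X^k>2k+b_k$. Define
\[
W^\pm=\sum_{k=1}^N\sum_{\zeta\in\Sigma_k}e^{b_k}\one_{F^\pm_{k,\zeta}}\chi_{k,\zeta},\qquad Z=Z_\e=\log(1+W^-)-\log(1+W^+).
\]
By Lemma \ref{sup}, $\E\|W^\pm(t)\|_\infty\le C\sum_ke^{-b_k}<\infty$, which gives (i).

The Cauchy--Schwarz inequality bounds $|\nabla W^\pm|^2$ by $CW^\pm\sum e^{2k+b_k}\one_{F^\pm_{k,\zeta}}\one_{B(\zeta,2\ell_k)}$. Hence
\[
|LZ|\le C\sum_{\pm}\sum_{k,\zeta}e^{2k+b_k}\one_{F^\pm_{k,\zeta}}\one_{B(\zeta,2\ell_k)}.
\]
The terms with $k\le K$ add up to at most a deterministic constant $C_K$. At time $t$ the remaining terms have expected $L^1(\T)$ norm at most $C\sum_{k>K}e^{-b_k}$. This proves (ii).

Replacing $\xi$ by $-\xi$ changes the signs of $X$ and $Z$. So in the rest of the proof it suffices to consider $a\ge0$.

\emph{Step 2. First moments.}
Fix $z\in Q$, and let $\hat\PP$ have density $e^{aX_\e(z)-a^2c_\e/2}$ with respect to $\PP$. Thus $\E[M^a_\e(z)\,\cdot\,]=\kappa_\e(a)\hat\E[\,\cdot\,]$. By the Cameron--Martin theorem, passing to $\hat\PP$ adds to $\xi$ the non-negative function $a\cK(z-\cdot)$. This raises all the fields $X^k$, and $S_k:=X^k(z)-akv$ is a centered random walk under $\hat\PP$.

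Let $D_k$ be the union of the events $F^-_{k,\zeta}$ with $z\in B(\zeta,2\ell_k)$, and let $D_0=\emptyset$. Since the fields have been raised, $\hat\PP(D_k)\le\PP(D_k)\le Ce^{-2k}$. Put $\Gamma_j=\Gamma_j(z)=1+\sum_{k\le j}e^{b_k}\one_{D_k}$. By bounded overlap and Minkowski's inequality,
\begin{equation}\label{Gamma}
1+W^-(z)\le C\Gamma_N,\qquad\hat\E\,\Gamma_N^q\le C_q\quad(q\ge1).
\end{equation}
The balls $B(\zeta,\ell_k)$ cover $Q$, so
\begin{equation}\label{suppress}
X^k(z)>2k+b_k\quad\Longrightarrow\quad W^+(z)\ge e^{b_k}.
\end{equation}
For $K\ge1$ define
\[
H_K(z)=\{X^k(z)\le2k-b_k\ \text{ for all }K\le k\le N\},
\]
which is the whole space if $K>N$. We claim that
\begin{align}
\kappa_\e(a)\,\hat\E\big[e^{aZ(z)}\Gamma_N\big]&\le C\quad\text{for all }a\in[0,\bar a],\label{first}\\
\lim_{K\to\infty}\sup_{\e,z}\ \kappa_\e(a)\,\hat\E\big[e^{aZ(z)};H_K(z)^c\big]&=0\quad\text{for each }a\in[0,\bar a].\label{second}
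\end{align}

For $a\ne2$, \eqref{first} follows from \eqref{Gamma}. For $a<2$ the walk $X^k(z)$ has drift $av$ under $\hat\PP$, and the Gaussian tail bound gives $\hat\PP(H_K(z)^c)\le C_a\sum_{k\ge K}e^{-c_ak}$. Then \eqref{second} follows from \eqref{Gamma} and the Cauchy--Schwarz inequality.

For $a>2$, by \eqref{Gamma} and \eqref{suppress},
\[
\hat\E\,e^{aZ(z)}\le Ce^{-ab_N}+C\,\hat\PP\big(X^N(z)\le2N+b_N\big)^{1/2}\to0\quad\text{as }N\to\infty,
\]
uniformly in $z$. This implies \eqref{second}, because $H_K(z)^c$ is empty unless $N\ge K$. Together with \eqref{first} and dominated convergence in $a$, it also proves (iv).

Now let $a=2$, so that $S_k\le X^k(z)-2k\le S_k+2$. Let $j$ be the largest $k\in[1,N]$ such that $S_k>b_k$ or $D_k$ occurs, and put $j=0$ if there is none. Then $\Gamma_N=\Gamma_j$, and $S_k\le b_k$ for $k>j$. By \eqref{suppress},
\[
e^{2Z(z)}\Gamma_N\le Cw_j,\qquad\text{where }\ w_j:=\Gamma_j^3\big(e^{-2b_j}+\one_{D_j}\big).
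\]
Put $i(j)=\min(j+j_0,N)$. On $H_K(z)^c$ there is $k\in[K,N]$ with $S_k\ge-b_k-2$. Hence, for $1\le K\le N$,
\[
e^{2Z(z)}\Gamma_N\le C\sum_{j=0}^Nw_j\one_{E_{i(j),0}},\qquad
e^{2Z(z)}\one_{H_K(z)^c}\le C\sum_{j=0}^Nw_j\one_{E_{i(j),K}}.
\]
For deterministic $j$ we have $\hat\E w_j^2\le Ce^{-4b_j}$. By \eqref{gap}, $w_j$ depends only on the noise outside $B(z,r_{i(j)})$. It is therefore independent of the steps of $S$ after time $i(j)$. Lemma \ref{walk} and the Cauchy--Schwarz inequality give, for $0\le K\le N$,
\[
\sum_j\hat\E\big[w_j;E_{i(j),K}\big]\le C(K+1)^{-1/4}N^{-1/2}\sum_{j\ge0}(j+1)^3e^{-2b_j}.
\]
Since $\kappa_\e(2)\le C\sqrt N$, both \eqref{first} and \eqref{second} follow.

\emph{Step 3. Second moments.}
We show that for fixed $a$ and $K$,
\begin{equation}\label{twopoint}
\sup_{\e,t}\E\,\mathcal E\big(\one_{H_K(t,\cdot)}M^a_\e(t,\cdot)\big)<\infty.
\end{equation}
For $z=(t,x)$ and $z'=(t,x')$ put
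\[
\Pi(x,x')=\E\big[M^a_\e(z)M^a_\e(z');H_K(z)\cap H_K(z')\big].
\]
If $N\le K$, then $\Pi\le\kappa_\e(a)^2e^{a^2c_\e}\le C_K$. So let $N>K$, and let $j$ be the smallest index in $[K,N]$ with $4r_j\le|x-x'|$. If $j>K$, then $|x-x'|\le Ce^{-j}$.

The balls $B=B(z,r_j)$ and $B'=B(z',r_j)$ are disjoint, and they are empty if $j=N$. Write
\[
X_\e(z)=O+R+I,\qquad X_\e(z')=O'+R'+I'.
\]
Here $O,O'$ collect the noise outside $B\cup B'$, the terms $I,R'$ collect the noise in $B$, and $I',R$ collect the noise in $B'$. Thus $X^j(z)=O+R$ and $X^j(z')=O'+R'$, and the variances of $O$ and $O'$ are at most $j+1$. On $B$ we have $\cK(z'-w)\le Cr_j^{-2}$, and $\int_B\cK(z-w)\,dw\le Cr_j^2$. Therefore
\begin{equation}\label{cross}
\operatorname{Var}R'\le C,\qquad0\le\operatorname{Cov}(R',I)\le C,
\end{equation}
and the same holds for $R,I'$. For $a\le1$ this already gives
\[
\Pi\le\exp\big(\operatorname{Cov}(X_\e(z),X_\e(z'))\big)\le Ce^j.
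\]

Let $a>1$, and put
\[
\mathcal I=e^{aI-a^2\operatorname{Var}(I)/2},\qquad\Theta=\max_{j\le k\le N}\big(X^k(z)-X^j(z)-2(k-j)\big)\ge0.
\]
Both depend only on the noise in $B$. On $H_K(z)$ we have $X^j(z)\le2j-b_j-\Theta$, so
\[
\one_{H_K(z)}M^a_\e(z)\le\kappa_\e(a)\,e^{(a-1)(2j-b_j)-a^2j/2}\,e^{O+R}\,\mathcal I\,e^{-(a-1)\Theta}.
\]
Multiply this by the corresponding bound at $z'$. The expectation factorizes over $B$, $B'$ and the complement of their union, and $\E e^{O+O'}\le Ce^{2j}$. Hence
\[
\Pi\le C\kappa_\e(a)^2\,e^{(2-(a-2)^2)j-2(a-1)b_j}\,\varrho\,\varrho',\qquad\varrho:=\E\big[e^{R'}\mathcal I\,e^{-(a-1)\Theta}\big],
\]
where $\varrho'$ is defined symmetrically.

By \eqref{cross}, $\varrho\le\E[e^{R'}\mathcal I]\le C$. If $a=2$ we can do better. Change the measure by the normalized density $e^{R'}\mathcal I$. Since $\cK\ge0$, this shifts $X^k(z)-X^j(z)$ by at least $2(k-j)$. Thus, by the first bound in \eqref{ballot},
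\[
\varrho\le C\,\E\exp\Big(-\max_{l\le N-j}S_l\Big)\le C(N-j+1)^{-1/2},
\]
where $S$ is a centered walk. The same bounds hold for $\varrho'$. As $N\le(j+1)(N-j+1)$, we obtain for every $a>1$
\[
\Pi\le C(j+1)\,e^{(2-(a-2)^2)j-2(a-1)b_j}.
\]

The pairs with $j=K$ contribute at most $C_K$ to \eqref{twopoint}. For a given $j>K$, the integral of $\omega(|x-x'|)^{-1}$ over the corresponding pairs is at most $Cj^2e^{-2j}$. Now \eqref{twopoint} follows from the convergence of $\sum_jj^2e^{-j}$ when $a\le1$, and of $\sum_jj^3e^{-(a-2)^2j-2(a-1)b_j}$ when $a>1$.

\emph{Step 4. Proof of \textup{(iii)}.}
Fix $a$, and put $m^a=e^{aZ(t)}M^a_\e(t,\cdot)$. Let $m'$ be the restriction of $m^a$ to the points $x$ at which $H_K(t,x)$ holds and $\Gamma_N(t,x)\le\lambda$. By \eqref{first} and \eqref{second}, $\E\|m^a-m'\|$ is small, uniformly in $\e$ and $t$, once $K$ and $\lambda$ are large. By \eqref{Gamma}, $m'\le(C\lambda)^a\one_{H_K}M^a_\e$, so $\E\,\mathcal E(m')$ is bounded by \eqref{twopoint}. Therefore \eqref{energy} gives
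\[
\sup_{\e,t}\E\,d^0_\Lambda(m^a)\to0\quad\text{as }\Lambda\to\infty.
\]
By \eqref{first}, $\E\,d^0_\Lambda(m^a)\le\E\|m^a\|\le C$ for all $a$. Now (iii) follows from \eqref{slice} and dominated convergence in $a$, applied along any sequence $(\e_n,t_n,\Lambda_n)$ with $\Lambda_n\to\infty$.
\end{proof}

\section{Main results}

We first define the measure $M$ in \eqref{limit}. Let $\phi$ have law $\gamma_0$, and split $M_\e[\phi]$ according to whether $|a|<2$, $|a|=2$ or $|a|>2$. The first part converges weakly, in probability, by Proposition \ref{gmc} and dominated convergence in $a$, since $M^a_\e[\phi]$ has expected mass one. The second part involves at most two charges, and Proposition \ref{gmc} applies to each. The third part tends to zero in probability by Proposition \ref{corrector}(i),(iv). Thus
\begin{equation}\label{Mlimit}
M_\e[\phi]\to M[\phi]\quad\text{weakly on }A\times\T,\text{ in }\gamma_0\text{-probability}.
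\end{equation}
The finite measure $M[\phi]$ does not depend on $\rho$ and is carried by $\{|a|\le2\}$. We put $M_t=M[X(t)]$ and $M=dt\,M_t$.

\begin{theorem}\label{main}
Assume \textup{(H)}.
\begin{enumerate}[\rm(i)]
\item Almost surely, $M$ is diffuse and, for every $y_0\in L^1(\T)$, equation \eqref{limit} has exactly one solution $Y$ in the sense of Definition \ref{sol}. Any two solutions satisfy $\|Y_1(t)-Y_2(t)\|_1\le\|Y_1(0)-Y_2(0)\|_1$ for $t\in[0,T]$.
\item Let $y_0$ be any $L^1(\T)$-valued random variable, and let $\Phi_\e$ solve \eqref{moll}. Then
\[
\sup_{t\le T}\|\Phi_\e(t)-X_\e(t)-Y(t)\|_1\to0\quad\text{in probability as }\e\to0.
\]
In particular, $\Phi_\e\to\Phi:=X+Y$ in probability in $C([0,T];H^{-s}(\T))$ for every $s>1$.
\end{enumerate}
\end{theorem}

\begin{proof}
The function $Y_\e=\Phi_\e-X_\e$ solves \eqref{det} with $M_\e$, $\mu=0$ and initial value $\rho_\e*y_0$. Take any sequence $\e_n\to0$. By \eqref{Mlimit}, stationarity and Fubini's theorem, we may pass to a subsequence such that, almost surely, $M_{\e_n,t}\to M_t$ weakly for a.e.\ $t$.

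By Proposition \ref{corrector} and \eqref{slice}, there are numbers $\Lambda_l$ such that
\[
\sup_\e\E\big[d_{\Lambda_l}(LZ_\e)+d_{\Lambda_l}(e^{aZ_\e}M_\e)\big]\le4^{-l},\qquad l\ge1.
\]
Put
\[
\cN_\e=\|Z_\e(0)\|_\infty+\int_0^T\|Z_\e(t)\|_\infty\,dt+\sum_{l\ge1}2^l\big[d_{\Lambda_l}(LZ_\e)+d_{\Lambda_l}(e^{aZ_\e}M_\e)\big].
\]
Then $\E\cN_\e\le C$. For a fixed realization, condition (C) holds along every subsequence on which $\cN_{\e_n}$ is bounded. Propositions \ref{apriori} and \ref{closure} apply along such a subsequence.

By Fatou's lemma, $\liminf_n\cN_{\e_n}<\infty$ almost surely, and this event does not involve $y_0$. Together with Proposition \ref{contraction}, this proves (i). The solution $Y$ is measurable, since it is the limit of $Y_{\e_n}$ along the indices for which $\cN_{\e_n}\le1+\liminf_k\cN_{\e_k}$.

The same two propositions show that, for every $\lambda>0$,
\[
\one_{\{\cN_{\e_n}\le\lambda\}}\sup_t\|Y_{\e_n}(t)-Y(t)\|_1\to0\quad\text{almost surely}.
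\]
Since $\PP(\cN_{\e_n}>\lambda)\le C/\lambda$, we get $Y_{\e_n}\to Y$ in probability. The original sequence was arbitrary, so the first assertion of (ii) follows. The second follows from the embedding $L^1(\T)\subset H^{-s}(\T)$ and the convergence $X_\e\to X$ in $C([0,T];H^{-s}(\T))$.
\end{proof}

The factor $\sqrt{\log(1/\e)}$ at $|a|=2$ cannot be omitted. Without it the measures $M^{\pm2}_\e$ become smaller, so Proposition \ref{corrector} remains true, and they tend to zero at each fixed time. The above proof then shows that the critical charges disappear from the limit equation.

Finally we identify the equilibrium. Put $V(\phi)=\|M[\phi]\|$, and define the Gibbs measure and the corresponding probability by
\[
\gamma_\sigma=\Xi^{-1}e^{-V/2\pi}\gamma_0,\qquad\PP_\sigma=\Xi^{-1}e^{-V(X(0))/2\pi}\,\PP,
\]
where $\Xi>0$ is the normalizing constant. The probability $\PP_\sigma$ is equivalent to $\PP$. Under $\PP_\sigma$ the field $X(0)$ has law $\gamma_\sigma$, and the restriction of $\xi$ to positive times is a white noise independent of $X(0)$.

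\begin{theorem}\label{gibbs}
Assume \textup{(H)}, and let $\Phi=X+Y$, where $Y$ solves \eqref{limit} with $y_0=0$. Then under $\PP_\sigma$ the field $\Phi(t)$ has law $\gamma_\sigma$ for every $t\in[0,T]$.
\end{theorem}

\begin{proof}
Put $V_\e(\phi)=\|M_\e[\phi]\|$, and define $\Xi_\e$, $\gamma_\e$, $\PP_\e$ as above with $V_\e$ in place of $V$. By \eqref{Mlimit} and bounded convergence, $\Xi_\e\to\Xi$, and $\gamma_\e\to\gamma_\sigma$, $\PP_\e\to\PP_\sigma$ in total variation. We consider only those $\e$ for which $\Xi_\e\ge\Xi/2$.

\emph{Step 1. A stationary approximation.}
The function $V_\e$ is smooth and convex on $H^{-1}(\T)$. Its $L^2$ gradient $\nabla V_\e(\phi)=\rho_\e*\langle aM_\e[\phi]\rangle$ is Lipschitz on bounded sets, as a map from $H^{-1}$ to $L^2$. Consider
\begin{equation}\label{grad}
L\Psi_\e+\nabla V_\e(\Psi_\e)=\sqrt{4\pi}\,\xi,\qquad\Psi_\e(0)=X(0).
\end{equation}
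By convexity, $\frac{d}{dt}\|\Psi_\e-X\|_2\le\|\nabla V_\e(X)\|_2$, so \eqref{grad} has a unique global solution.

This equation preserves $\gamma_\e$. Indeed, replace $\rho_\e$ in $V_\e$ by a symmetric partial sum of its Fourier series. Then \eqref{grad} splits into a finite-dimensional Langevin equation with convex potential and an independent Ornstein--Uhlenbeck process, for which the assertion is classical. The partial sums converge in $C^\infty(\T)$, and the above bounds are uniform along them. So the solutions and the Gibbs densities converge. Thus $\Psi_\e(t)$ has law $\gamma_\e$ under $\PP_\e$.

\emph{Step 2. Passage to the limit.}
Put $\tilde Y_\e=\rho_\e*(\Psi_\e-X)$ and $\tilde\nu_\e=ae^{a\tilde Y_\e}M_\e$. Then
\[
\tilde Y_\e=G\big(0,-\rho_\e*\rho_\e*\langle\tilde\nu_\e\rangle\big),\qquad\tilde\nu_\e=a\,dt\,M_\e[\Psi_\e(t)].
\]
Since $d^0_\Lambda(M_\e[\phi])\le V_\e(\phi)$ and $se^{-s/2\pi}\le2\pi$ for $s\ge0$, Step 1 and \eqref{slice} give
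\[
\E_\e\,d_{\bar a\Lambda}(\tilde\nu_\e)\le\bar aT\int d^0_\Lambda(M_\e[\phi])\,\gamma_\e(d\phi)\le\frac{2\bar aT}{\Xi}\,\E\min\big\{d^0_\Lambda(M_{\e,0}),2\pi\big\}.
\]
We have $M_{\e,0}\le e^{\bar a\|Z_\e(0)\|_\infty}e^{aZ_\e(0)}M_{\e,0}$. So by Proposition \ref{corrector}(i),(iii), the right-hand side tends to zero as $\Lambda\to\infty$, uniformly in $\e$.

Choose $\Lambda_l'$ such that $\tilde\cN_\e=\sum_l2^ld_{\Lambda'_l}(\tilde\nu_\e)$ satisfies $\E_\e\tilde\cN_\e\le1$. With $\cN_\e$ as in the previous proof,
\[
\limsup_{\e\to0}\PP_\sigma\big(\cN_\e+\tilde\cN_\e>\lambda\big)\le C/\lambda.
\]
We now repeat the last part of that proof with $\cN_\e+\tilde\cN_\e$ in place of $\cN_\e$, using Proposition \ref{closure} with $\pi_n=\rho_{\e_n}*\rho_{\e_n}$. It gives $\tilde Y_\e\to Y$ in $\PP_\sigma$-probability. Hence
\[
\rho_\e*\Psi_\e(t)=X_\e(t)+\tilde Y_\e(t)\to\Phi(t)\quad\text{in }H^{-2}(\T),\text{ in }\PP_\sigma\text{-probability}.
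\]
On the other hand, the law of $\Psi_\e(t)$ under $\PP_\sigma$ tends to $\gamma_\sigma$ in total variation. Therefore the law of $\rho_\e*\Psi_\e(t)$ tends weakly to $\gamma_\sigma$, and $\Phi(t)$ has law $\gamma_\sigma$.
\end{proof}

\end{document}
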